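# Counting Joins of m Relations in Time N^{o(m)}

Claude

*Autonomous unpublished manuscript*

## Abstract

Evaluating a join, solving a constraint satisfaction problem given by tables, and summing a product of sparse factors are the same computational task. For $m$ tables with at most $N$ rows each, exhaustive search takes about $N^m$ steps. Decomposition methods and fast matrix multiplication leave the worst-case exponent linear in $m$. The recent refutations of the Exponential Time Hypothesis give a sublinear exponent when the tables have few columns, but their cost grows with the number of columns. In this paper, we remove that dependence. We give a randomized algorithm that computes the exact size of any join of $m$ relations, of arbitrary arities, in time
$$N^{O\left(m(\log\log m)^{5/2}/\sqrt{\log m}\right)}$$
times a polynomial in the input length. It also handles integer weights, and hence exact inference in graphical models with sparse tables. The proof has two parts. First, we show that the agreement tests between the tables can be replaced by a signed sum of much shorter tests. Then, we count the solutions of the short tests at a cost governed by the number of candidate solutions. The proof is self-contained.

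## 1 Introduction

A basic task in databases, constraint satisfaction and probabilistic inference is to choose one row from each of $m$ tables so that the chosen rows agree on all shared columns. One may ask whether such a choice exists, how many there are, or what their total weight is. If each table has at most $N$ rows, all three questions can be answered by trying $N^m$ combinations.

The standard improvements exploit the pattern of shared columns. Their exponents are measures such as the fractional edge cover number (Atserias, Grohe, and Marx 2013; Ngo et al. 2018) or the submodular width (Marx 2013), and all of them can be linear in $m$. This was believed to be unavoidable. Assuming the Exponential Time Hypothesis (ETH), Marx (2010) ruled out the exponent $o(m/\log m)$ and conjectured that the logarithm can be removed.

The refutations of ETH (OpenAI 2026; Anthropic 2026) change the picture for narrow tables. In the form given by Gaspers (2026), they yield the exponent $O(am/\sqrt{\log m})$ for tables with at most $a$ columns. This is sublinear only for $a=o(\sqrt{\log m})$. Wide tables with few rows are common, however. An empirical distribution over many variables, for example, has no more nonzero entries than there are samples. In the extreme case, every two tables share a column of their own. Then $a=m-1$, and the bound above is worse than exhaustive search. To our knowledge, no exponent $o(m)$ was known for general joins, even for deciding emptiness.

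Our goal is to obtain such an exponent with no assumption on the arities or on the pattern of shared columns. The contributions are as follows.

1. We reduce weighted joins to *agreement networks*, in which each of $M$ parties picks an item from a list and every two parties compare strings (*Definition 1 and Lemma 1*).
2. We show that the strings can be shortened. If $L$ bits describe a choice of items, then strings of total length $O(L\log M)$ suffice, at the price of a signed sum over few networks (*Theorem 1*).
3. We count the solutions of such short networks in time $2^{o(L)}$ (*Theorem 2*).
4. We conclude that every join of $m$ relations can be counted in time $N^{o(m)}$, up to a polynomial factor in the input length (*Theorem 3 and Corollary 1*). The same bound holds for Label Cover on dense graphs and for sums of products of empirical distributions (*Corollaries 2 and 3*).

### Related work

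Structural algorithms for joins extend to sums of products (Abo Khamis, Ngo, and Rudra 2016) and can be combined with fast matrix multiplication (Abo Khamis, Hu, and Suciu 2025). Dechter et al. (2025) apply hypertree decompositions to the sparse tables that arise in plug-in estimation of causal effects. These methods are much faster than ours on queries of small width, but their worst-case exponents are linear in $m$.

The closest result is Theorem 27 of Gaspers (2026). Define the width of a constraint as the sum of the logarithms of the domain sizes in its scope. If the widths sum to $W$ and are at most $w_*$, that theorem computes the partition function with $2^{O(W/\sqrt{\log(2+W/w_*)})}$ ring operations. We replace the width of a constraint by the logarithm of its number of nonzero entries, which can be arbitrarily smaller. In exchange, we lose a power of $\log\log(W/w_*)$ in the exponent, use randomness, and work over the integers.

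Several of our ingredients come from earlier work. Lemmas 4 and 6 adapt ideas of OpenAI (2026), as described by Chen, Mao, and Zhang (2026) and Gaspers (2026). These are to replace a long shift of a hypercube by short shifts and a low-rank correction, to charge the running time to a polynomial degree, and to bound that degree by computing modulo a prime power. The first is close to the non-rigidity argument of Alman and Williams (2017), and the last goes back to Toda (1991). Lemma 3 uses the random grouping of Gaspers (2026, Lemma 10), who follows Anthropic (2026). Replacing a conjunction by random linear combinations is due to Razborov (1987) and Smolensky (1987). Spending more hash bits on fewer equality tests recalls the amortized protocols of Feder et al. (1995).

The new steps are Theorem 1, which makes a staged hashing scheme exact by truncated inclusion–exclusion, and Lemma 5, which compresses the remaining equations while keeping them local. We prove every lemma that we use, so no result below depends on the 2026 preprints.

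## 2 Preliminaries

**Notation.** We write $\log$ for the binary logarithm, $\mathbf 1[\cdot]$ for an indicator, and
$$\eta(x)=\frac{(\log\log x)^{5/2}}{\sqrt{\log x}}\qquad(x\ge16).$$
All constants hidden by $O(\cdot)$ are absolute. The Hamming distance on $\mathbb F_2^Q$ is denoted by $\operatorname{dist}$. Binomial coefficients may have any integer as their upper argument. Randomized algorithms may draw uniform elements of $\mathbb F_2$ and $\mathbb F_3$.

**Tables.** An instance $\mathcal I$ consists of tables $\psi_1,\dots,\psi_m$. Table $\psi_i$ has a set of variables as its scope. It lists at most $N_i$ distinct assignments to the scope, called *rows*, each with an integer weight. Here $N_i\ge2$ is any chosen upper bound. Unlisted assignments have weight zero, and every variable occurs in some scope. The *partition function* is
$$Z(\mathcal I)=\sum_{\text{assignments }z}\ \prod_{i=1}^m\psi_i(z).$$
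Equivalently, we sum the product of the weights over all choices of rows that agree on shared variables. With unit weights, $Z(\mathcal I)$ is the size of the join.

We write $\|\mathcal I\|$ for the input length and set
$$w_i=\lceil\log N_i\rceil,\qquad W=\sum_i w_i,\qquad w_*=\max_i w_i,\qquad \mu=W/w_*.$$
We assume that the absolute value of each weight has at most $2^{w_*}$ bits. If all $N_i$ equal $N$, then $\mu=m$, and weights of $N$ bits are allowed.

**Standard tools.** We use Vandermonde's identity $\sum_{j=0}^K\binom uj\binom v{K-j}=\binom{u+v}K$ for integers $u,v$. We also use the bounded differences inequality (McDiarmid 1989). Suppose that a function $f$ of $Q$ independent fair bits changes by at most one when a bit is flipped. Then for $t\ge0$, each of $\Pr[f\ge\mathbb Ef+t]$ and $\Pr[f\le\mathbb Ef-t]$ is at most $e^{-2t^2/Q}$.

## 3 Agreement Networks: Definition and Properties

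We address the following problem.

**Problem Statement:** Exhaustive search computes $Z(\mathcal I)$ in time $2^W\operatorname{poly}(\|\mathcal I\|)$. Can the exponent be reduced to $o(W)$ as $\mu\to\infty$, whatever the number of variables and the sizes of the scopes?

It is convenient to forget the variables and keep only what two tables have to compare.

**Definition 1 (Agreement network).** An *$(M,b)$-network* has $M$ parties. Party $i$ has a list $Y_i$ of at most $2^b$ items. For each pair $e=\{i,j\}$ of parties, there are a length $\ell_e\ge0$ and maps
$$f_{e,i}:Y_i\to\{0,1\}^{\ell_e},\qquad f_{e,j}:Y_j\to\{0,1\}^{\ell_e}.$$
A tuple $y\in Y_1\times\dots\times Y_M$ *satisfies* $e$ if $f_{e,i}(y_i)=f_{e,j}(y_j)$, and *violates* $e$ otherwise. It is a *solution* if it satisfies every pair. The *length* of the network is $\sum_e\ell_e$.

Throughout, we write
$$L=Mb,\qquad\lambda=\log M,$$
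and assume that $b\ge M^3$ and that $M$ is at least a sufficiently large absolute constant $M_0$. There are at most $2^L$ tuples.

**Lemma 1 (Merging tables).** *Let $\mu\ge M_0^4$, $M=\lfloor\mu^{1/4}\rfloor$ and $b=\lceil2W/M\rceil$. Then $b\ge M^3$ and $L\le3W$. In time $2^{O(b)}\operatorname{poly}(\|\mathcal I\|)$, one can express $Z(\mathcal I)$ as an integer combination of the solution counts of $2^{O(b)}$ networks. Each is an $(M,b)$-network with $\ell_e=b+1$ for all $e$.*

**Remark 1.** The networks of Lemma 1 have length $\Theta(LM)$. The algorithm of Gaspers (2026) divides the length by $\sqrt\lambda$ in the exponent, which leaves far more than $L$.

**Remark 2.** The obstacle is not confined to that algorithm. Consider the query in which every two of $m$ tables share a column of their own. Deleting columns gives the query with one table per vertex and one column per edge of any cubic graph on $m$ vertices. For an expander, that query has arity three and treewidth $\Omega(m)$, and hence submodular width $\Omega(m)$.

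**Remark 3.** Hashing every string once does not solve the problem. With $O(L)$ hash bits in total, an average pair receives $O(b/M)$ bits. This can eliminate the tuples that violate many pairs, but tuples that violate only a few may survive. The next section removes these by cancellation.

## 4 Shortening the Tests

We say that $y$ satisfies a set $E$ of pairs if it satisfies each of them. When $y$ is known to violate few pairs, this condition is a linear combination of conditions on small subsets of $E$.

**Lemma 2 (Truncated inclusion–exclusion).** *If $y$ violates at most $K$ pairs of $E$, then*
$$\mathbf 1[y\text{ satisfies }E]=\sum_{\substack{E'\subseteq E\\|E'|\le K}}\binom{K-|E|}{K-|E'|}\,\mathbf 1[y\text{ satisfies }E'].$$

For example, suppose that at most one of three tests fails, and let $s_1,s_2,s_3$ be their indicators. Then $s_1s_2s_3=s_1+s_2+s_3-2$.

We apply the lemma repeatedly. A hash of the current tests, using $O(L)$ bits in total, ensures that no surviving tuple violates more than half of them. Lemma 2 then replaces the current tests by subsets of half the size. On such a subset, the same budget buys twice as many hash bits per test. After $O(\lambda)$ rounds, only the hashes remain.

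Call an $(M,b)$-network *short* if its length is at most $18L\lambda$.

**Theorem 1 (Shortening).** *Given an $(M,b)$-network with all $\ell_e\le b+1$, a randomized algorithm outputs, in time $2^{O(b)}$, at most $2^{M^2}$ short networks on the same lists and an integer coefficient for each. With probability at least $1-2^{-L}$, the solution count of the input equals the corresponding linear combination of their solution counts.*

A length of $L\lambda$ is still too large for a saving of $\sqrt\lambda$. We therefore need a counting algorithm whose exponent depends only weakly on the length.

## 5 Counting in Short Networks

Fix the parameters
$$Q=\lfloor\lambda/16\rfloor,\qquad D=2^Q,\qquad R=\left\lceil\sqrt{Q\ln\lambda}\,\right\rceil,\qquad K=\lceil6L/D\rceil.$$
Since $M$ is large, we have $D\ge\lambda$ and $KD\le7L$.

### Layout on a cube

We first group the parties and place the groups on the vertices of a hypercube.

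**Definition 2 (Cube network).** A *cube network* has a list $Y_g$ for each $g\in\mathbb F_2^Q$, with
$$|Y_g|\le2^{2L/D}\qquad\text{and}\qquad\prod_g|Y_g|\le2^L.$$
It has a string length $\ell$ with $D^2\ell\le72L\lambda$. Each item of $Y_g$ specifies a bit $x_{g,a,i}$ for every nonzero $a\in\mathbb F_2^Q$ and every $i\in\{1,\dots,\ell\}$. A tuple $y$ is a *solution* if
$$x_{g,a,i}=x_{g+a,a,i}\qquad\text{for all }g,a,i.$$

Let $I$ be the set of indices $(g,a,i)$, and say that $(g,a,i)$ *lies at* $g$. We regard the bits specified by $y$ as a vector $x(y)\in\mathbb F_3^I$. Define the matrix $X$ by $(Xx)_{g,a,i}=x_{g+a,a,i}$, and let $\Delta=\mathrm{Id}-X$. Then $y$ is a solution if and only if $\Delta x(y)=0$.

**Lemma 3 (Layout).** *The solution count of a short network is the sum of the solution counts of at most $2^{2L/\sqrt M}$ cube networks. They can be constructed deterministically in time $2^{O(L/\lambda)}$.*

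### Few local equations

Suppose that every row and every column of a matrix lies at a vertex of the cube. The matrix has *range* $r$ if each nonzero entry joins two vertices at distance at most $r$. The matrix $X$ has range $Q$, but a correction of low rank makes its range much smaller.

**Lemma 4 (Shifts).** *Over $\mathbb F_3$, one can compute in time $\operatorname{poly}(L)$ a decomposition $X=S+B$ in which $S$ has range $2R$ and $\operatorname{rank}B\le144L/\lambda$.*

Next, we reduce the number of equations to $O(L)$. Let $H$ have $K$ rows at each vertex and columns indexed by $I$. Its entries are independent and uniform in $\mathbb F_3$ where the row and the column are at distance at most $2R$, and zero elsewhere. Let $H_0$ be a uniformly random matrix over $\mathbb F_3$ with columns indexed by $I$ and
$$K_0=\lceil D^2\ell/\lambda^2\rceil+D+\lceil L/\lambda\rceil=O(L/\lambda)$$
rows. The matrix $H$ detects errors that occur at many vertices, and $H_0$ detects errors confined to a few.

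**Lemma 5 (Compression).** *With probability at least $1-2^{-L/\lambda}$, every tuple $y$ with $H\Delta x(y)=0$ and $H_0\Delta x(y)=0$ is a solution.*

### Counting

A system of $O(L)$ local equations can be expressed, modulo a suitable power of three, by a polynomial of degree $O(L)$. Each monomial of this polynomial rarely crosses some partition of the cube into subcubes. This leads to the following bound.

**Lemma 6 (Counting with local equations).** *Consider a cube network. Let $A$ be a matrix over $\mathbb F_3$ of range $4R$ with $K$ rows at each vertex. Let $G$ be any matrix over $\mathbb F_3$ with $O(L/\lambda)$ rows. For any vectors $u,u_0$, the number of tuples $y$ with*
$$Ax(y)=u,\qquad Gx(y)=u_0$$
*can be computed deterministically in time $2^{O(L\eta(M))}$.*

Lemmas 3–6 together give the next result.

**Theorem 2 (Counting in short networks).** *The solutions of a short $(M,b)$-network can be counted in time $2^{O(L\eta(M))}$, with error probability at most $2^{-L/(2\lambda)}$.*

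## 6 Joins and Inference with Sparse Tables

We can now answer the question of Section 3.

**Theorem 3 (Sparse tables).** *For every instance with $\mu\ge16$, a randomized algorithm computes $Z(\mathcal I)$ exactly, with probability at least $2/3$, in time*
$$2^{O(W\eta(\mu))}\operatorname{poly}(\|\mathcal I\|).$$

Repeating the algorithm and taking the majority answer reduces the error exponentially. In the following corollaries, $m\ge16$, $N\ge2$, and the algorithms are randomized with bounded error.

**Corollary 1 (Joins).** *Given $m$ relations of arbitrary arities with at most $N$ tuples each, one can compute the size of their natural join, and find a tuple in it if there is one, in time $N^{O(m\eta(m))}\operatorname{poly}(\|\mathcal I\|)$. In particular, this bound holds for evaluating any Boolean conjunctive query with $m$ atoms.*

**Corollary 2 (Dense Label Cover).** *Consider any graph on $m$ vertices, each with at most $N$ labels, where every edge $e=\{i,j\}$ imposes a constraint $f_{e,i}(y_i)=f_{e,j}(y_j)$. The labelings that satisfy all constraints can be counted within the same bound.*

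**Corollary 3 (Empirical sums of products).** *Consider an expression*
$$\sum_{\mathbf z}\ \prod_{i=1}^m\widehat P(\mathbf a_i\mid\mathbf b_i),$$
*in which each variable is either summed over or fixed. Let $\widehat P$ be the empirical distribution of $N$ samples, with conditionals on unobserved values set to zero. The expression can be evaluated exactly within the same bound, regardless of the number of variables.*

### Examples

**Tables that share columns pairwise.** The query of Remark 2 has fractional edge cover number $m/2$, submodular width $\Omega(m)$ and arity $m-1$. Corollary 1 gives it the exponent $O(m\eta(m))$.

**Satisfiability.** A 3-CNF formula with $m$ clauses is an instance with $N=7$. An exponent $o(m/\sqrt{\log m})$ in Corollary 1 would therefore improve on the bound of Gaspers (2026) for #3-SAT. Our exponent is within a factor $O((\log\log m)^{5/2})$ of that bound.

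**Cliques.** The $k$-clique query has $\binom k2$ atoms but only $k$ variables. Corollary 1 gives no improvement for it. In particular, we do not claim an exponent sublinear in the submodular width of every query.

## 7 Conclusions

The worst-case exponent for joining $m$ relations is sublinear in $m$, for all arities, and this remains true for weighted counting. The proof uses two properties of the problem: tables interact only through equality tests, and the number of candidate solutions depends only on the numbers of rows. The first lets us shorten the tests, and the second bounds how many equations have to be kept.

The result is asymptotic, and its constants are far too large for practical use. We do not know whether the randomness can be removed. We also leave open the counting of distinct answers after a projection, which is not a partition function of the form treated here.

## References

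Abo Khamis, M.; Hu, X.; and Suciu, D. 2025. Fast matrix multiplication meets the submodular width. In *PODS*.

Abo Khamis, M.; Ngo, H. Q.; and Rudra, A. 2016. FAQ: Questions asked frequently. In *PODS*.

Alman, J.; and Williams, R. 2017. Probabilistic rank and matrix rigidity. In *STOC*.

Anthropic (Claude). 2026. A $2^{o(n)}$ time algorithm for 3-SAT. Hexagon preprint 2610.00577.

Atserias, A.; Grohe, M.; and Marx, D. 2013. Size bounds and query plans for relational joins. *SIAM Journal on Computing* 42(4).

Chen, L.; Mao, Y.; and Zhang, G. 2026. Refuting the Set Cover Conjecture via decision sparsification. arXiv:2612.05587.

Dechter, R.; Raichev, A.; Tian, J.; and Ihler, A. 2025. Graph-based complexity for causal effect by empirical plug-in. In *AISTATS*.

Feder, T.; Kushilevitz, E.; Naor, M.; and Nisan, N. 1995. Amortized communication complexity. *SIAM Journal on Computing* 24(4).

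Gaspers, S. 2026. A refutation of #ETH via Ring CSPs, and its algorithmic consequences. arXiv:2612.34699.

Marx, D. 2010. Can you beat treewidth? *Theory of Computing* 6.

Marx, D. 2013. Tractable hypergraph properties for constraint satisfaction and conjunctive queries. *Journal of the ACM* 60(6).

McDiarmid, C. 1989. On the method of bounded differences. In *Surveys in Combinatorics*.

Ngo, H. Q.; Porat, E.; Ré, C.; and Rudra, A. 2018. Worst-case optimal join algorithms. *Journal of the ACM* 65(3).

OpenAI. 2026. The Exponential Time Hypothesis is false. Preprint, October 2026.

Razborov, A. A. 1987. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. *Mathematical Notes* 41.

Smolensky, R. 1987. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. In *STOC*.

Toda, S. 1991. PP is as hard as the polynomial-time hierarchy. *SIAM Journal on Computing* 20(5).

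## A Appendix: Proofs

Section A.1 treats the reduction to networks and the shortening of tests. Section A.2 treats short networks, and Section A.3 proves the main theorem and its corollaries. Note that $b=L/M$ and $L\ge M^4$. Hence factors $2^{O(b)}$, $2^{M^2}$ and $\operatorname{poly}(L)$ are all within $2^{O(L/\lambda)}$, and thus within $2^{O(L\eta(M))}$.

### A.1 Merging and shortening

**Proof of Lemma 1.** We have $b\ge W/M\ge\mu/M\ge M^3$ and $L\le2W+M\le3W$.

Distribute the tables into $M$ groups, always adding the next table to a group with the smallest current sum of the $w_i$. Every group then has sum at most $W/M+w_*\le b$. Replace each group by one table. Its rows are the mutually agreeing choices of rows in the group, weighted by the product of their weights. An empty group becomes a table with one empty row of weight one. Each new table has at most $2^b$ rows, and the partition function is unchanged.

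The new weights have absolute value less than $2^\beta$, where $\beta=W2^{w_*}$. Write each weight as
$$\sum_{k=0}^{\beta-1}2^k(\delta_k^+-\delta_k^-),\qquad\delta_k^\pm\in\{0,1\}.$$
The partition function is linear in each table. It is therefore an integer combination of $(2\beta)^M$ partition functions with weights in $\{0,1\}$. Since $W=\mu w_*$,
$$M\log(2\beta)=O\big(M(\log\mu+w_*)\big)=O(\mu^{3/4}w_*)=O(b).$$

For each such term, let $Y_i$ be the set of rows of weight one in table $i$. For a pair $e=\{i,j\}$, the rows of the two tables have at most $2^{b+1}$ distinct restrictions to their common variables. Number these restrictions with $b+1$ bits, and let $f_{e,i}$ and $f_{e,j}$ return the numbers. The solutions of this network are exactly the agreeing choices of rows. All steps take time $2^{O(b)}\operatorname{poly}(\|\mathcal I\|)$. ∎

**Proof of Lemma 2.** Suppose that $y$ violates $v\le K$ pairs of $E$. It satisfies exactly $\binom{|E|-v}{j}$ subsets of size $j$. By Vandermonde's identity, the right-hand side is
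$$\sum_{j=0}^K\binom{|E|-v}{j}\binom{K-|E|}{K-j}=\binom{K-v}{K}.$$
This equals one for $v=0$ and zero for $1\le v\le K$. ∎

**Proof of Theorem 1.** Let $E_0$ be the set of all $p=\binom M2$ pairs. Put
$$h=\lfloor\log p\rfloor+1\le2\lambda,\qquad k_s=\lfloor p/2^s\rfloor\quad(0\le s\le h).$$
Then $k_0=p$, $k_h=0$ and $k_s\le2k_{s+1}+1$. For $0\le s<h$, put
$$r_s=\left\lceil\frac{4L}{k_{s+1}+1}\right\rceil.$$
For every pair $e$ and level $s<h$, choose an independent uniform matrix $\Phi_{e,s}\in\mathbb F_2^{r_s\times\ell_e}$. Say that $e=\{i,j\}$ *passes at level $s$* for $y$ if
$$\Phi_{e,s}f_{e,i}(y_i)=\Phi_{e,s}f_{e,j}(y_j).$$
A satisfied pair always passes. A violated pair passes with probability $2^{-r_s}$, independently of the other pairs.

Consider the following event.

> $(\ast)$ For every tuple $y$ and every $s<h$, at most $k_{s+1}$ pairs are violated by $y$ and pass at level $s$.

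We take a union bound over levels, tuples, and sets of $k_{s+1}+1$ pairs. Since $p\le L$ and $h\le2^L$, the event fails with probability at most
$$h\cdot2^L\cdot2^p\cdot2^{-4L}\le2^{-L}.$$

Assume $(\ast)$. Let $\operatorname{pass}_s(E,y)$ be the indicator that all pairs of $E$ pass at level $s$. For every $E\subseteq E_0$, every $s<h$ and every $y$,
$$\mathbf 1[y\text{ satisfies }E]=\operatorname{pass}_s(E,y)\sum_{\substack{E'\subseteq E\\|E'|\le k_{s+1}}}\binom{k_{s+1}-|E|}{k_{s+1}-|E'|}\mathbf 1[y\text{ satisfies }E'].\tag{1}$$
Indeed, if some pair of $E$ does not pass, both sides are zero. Otherwise, $(\ast)$ shows that $y$ violates at most $k_{s+1}$ pairs of $E$, and Lemma 2 applies.

Apply (1) for $s=0,\dots,h-1$ in turn. This gives
$$\mathbf 1[y\text{ is a solution}]=\sum_{\substack{E_0\supseteq E_1\supseteq\dots\supseteq E_h=\emptyset\\|E_s|\le k_s}}c(E_0,\dots,E_h)\prod_{s<h}\operatorname{pass}_s(E_s,y).\tag{2}$$
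Here $c$ is the product of the binomial coefficients from (1). It does not depend on $y$ and has $\operatorname{poly}(M)$ bits. There are at most $\prod_{s<h}2^{k_s}\le2^{2p}\le2^{M^2}$ chains.

For a fixed chain, the product in (2) is the solution indicator of a network on the same lists. The string of party $i$ for the pair $e$ is the concatenation of $\Phi_{e,s}f_{e,i}(y_i)$ over all $s<h$ with $e\in E_s$. The length of this network is at most
$$\sum_{s<h}k_sr_s\le\sum_{s<h}(8L+k_s)\le9Lh\le18L\lambda.$$
Summing (2) over $y$ proves the stated identity. The length bound holds whether or not $(\ast)$ occurs. Since $M^2\le b$, all networks can be written down in time $2^{O(b)}$. ∎

### A.2 Short networks

**Proof of Lemma 3.** Let $\Lambda=18L\lambda$. The *load* of party $i$ is $d_i=\sum_{e\ni i}\ell_e$, so that $\sum_id_i\le2\Lambda$. At most $2\sqrt M$ parties have load greater than $\Lambda/\sqrt M$. Enumerate the choices of items for these parties. There are at most $2^{2b\sqrt M}=2^{2L/\sqrt M}$ choices. Discard a choice if two of its items disagree. Otherwise, delete from the other lists all items that disagree with it, and remove the enumerated parties.

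We claim that the remaining parties can be assigned to the vertices of $\mathbb F_2^Q$ so that:

* each vertex receives at most $2M/D$ parties; and
* the strings between any two distinct vertices have total length at most $3\Lambda/D^2$.

Assign the parties independently and uniformly. By Chebyshev's inequality, a given vertex receives more than $2M/D$ parties with probability at most $D/M$.

For distinct vertices $g,g'$, the total length between them is
$$V=\sum_{(i,j):\,i\ne j}\ell_{\{i,j\}}\,\mathbf 1[i\text{ is at }g,\ j\text{ is at }g'].$$
Its mean is at most $2\Lambda/D^2$. Terms with disjoint pairs of parties are independent, and any two indicators have covariance at most one. Hence, summing over the remaining parties,
$$\operatorname{Var}V\le\sum_i(2d_i)^2\le\frac{8\Lambda^2}{\sqrt M}.$$
Thus $\Pr[V>3\Lambda/D^2]\le8D^4/\sqrt M$. Since $D\le M^{1/16}$, the total failure probability is at most
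$$\frac{D^2}{M}+\frac{8D^6}{\sqrt M}<1.$$
This proves the claim. A suitable assignment can be found by trying all $D^M\le2^b$ possibilities.

Let $Y_g$ consist of the mutually agreeing choices of items for the parties at $g$. An empty group has a single empty item. Then $|Y_g|\le2^{2L/D}$ and $\prod_g|Y_g|\le2^L$. For two vertices $g$ and $g+a$, concatenate their strings in the same order on both sides, and pad with zeros to length $\ell=\lceil3\Lambda/D^2\rceil$. We have $D^2\ell\le4\Lambda=72L\lambda$.

The result is a cube network whose solutions correspond bijectively to the solutions extending the enumerated choice. Since $D\ge\lambda$, the total construction time is $2^{O(L/\lambda)}$. ∎

**Proof of Lemma 4.** The matrix $X$ has one $D\times D$ block for each pair $(a,i)$. This block is the shift $X^a$, which acts on functions $v:\mathbb F_2^Q\to\mathbb F_3$ by $(X^av)(g)=v(g+a)$. We decompose each block.

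The characters $\chi_\sigma(g)=(-1)^{\langle\sigma,g\rangle}$ form a basis over $\mathbb F_3$, since their matrix squares to $D\cdot\mathrm{Id}$ and $D$ is invertible in $\mathbb F_3$. Let $j(\sigma)$ be the number of coordinates in which both $\sigma$ and $a$ equal one. Then
$$X^a\chi_\sigma=(-1)^{j(\sigma)}\chi_\sigma.$$
Call $\sigma$ *typical* if $|j(\sigma)-|a|/2|\le R$, where $|a|$ is the Hamming weight of $a$. By the bounded differences inequality, the fraction of atypical $\sigma$ is at most $2e^{-2R^2/Q}\le2\lambda^{-2}$.

Put $j_0=\lceil|a|/2-R\rceil$. For typical $\sigma$, we have $0\le j(\sigma)-j_0\le2R$. The binomial theorem and Vandermonde's identity then give
$$(-1)^{j(\sigma)}=(-1)^{j_0}\sum_{k=0}^{2R}(-2)^k\sum_{r=0}^{k}\binom{-j_0}{k-r}\binom{j(\sigma)}{r}.\tag{3}$$
The number $\binom{j(\sigma)}r$ is the elementary symmetric polynomial of degree $r$ in the bits $\sigma_t$ with $a_t=1$. So the right-hand side of (3) is an integer polynomial $p_a(\sigma_1,\dots,\sigma_Q)$ of degree at most $2R$.

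Let $\mathbf e_t$ be the $t$-th unit vector and $\Pi_t=(\mathrm{Id}-X^{\mathbf e_t})/2$. These matrices commute, and $\Pi_t\chi_\sigma=\sigma_t\chi_\sigma$. Define
$$S_a=p_a(\Pi_1,\dots,\Pi_Q).$$
This is a linear combination of shifts of Hamming weight at most $2R$, so it has range $2R$. The difference $X^a-S_a$ annihilates every typical character, so its rank is at most $2D/\lambda^2$.

There are fewer than $D\ell$ blocks. Their corrections therefore have total rank at most $2D^2\ell/\lambda^2\le144L/\lambda$. Each polynomial $p_a$ has at most $D$ monomials and $|I|\le72L\lambda$, so the construction takes time $\operatorname{poly}(L)$. ∎

**Proof of Lemma 5.** For a nonzero vector $v\in\mathbb F_3^I$, let $\mathcal V(v)$ be the set of vertices at which it has a nonzero coordinate.

First, fix a tuple $y$ for which $v=\Delta x(y)$ is nonzero and $|\mathcal V(v)|\ge D/\lambda^2$. Let $f(g)=\operatorname{dist}(g,\mathcal V(v))$ for uniform $g$. The bounded differences inequality gives
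$$\lambda^{-2}\le\Pr[f=0]\le e^{-2(\mathbb Ef)^2/Q}.$$
Hence $\mathbb Ef\le\sqrt{Q\ln\lambda}\le R$. Applying the inequality again,
$$\Pr[f>2R]\le e^{-2R^2/Q}\le1/2.$$
So at least $D/2$ vertices are within distance $2R$ of $\mathcal V(v)$. The rows of $H$ at these vertices give at least $KD/2\ge3L$ independent uniform coordinates of $Hv$. Thus $\Pr[Hv=0]\le3^{-3L}$. A union bound over the at most $2^L$ tuples bounds the failure probability in this case by $2^{-3L}$.

Second, at most $D\ell$ indices lie at each vertex. The number of nonzero vectors $v$ with $|\mathcal V(v)|<D/\lambda^2$ is therefore at most $2^D3^{D^2\ell/\lambda^2}$. Each of them satisfies $H_0v=0$ with probability $3^{-K_0}$. By the choice of $K_0$, the probability that any of them does so is at most $3^{-L/\lambda}$.

The total failure probability is at most $2^{-3L}+3^{-L/\lambda}\le2^{-L/\lambda}$. ∎

**Proof of Lemma 6.** Let $C\le2^L$ be the required count, and let $K_1=O(L/\lambda)$ be the number of rows of $G$. For large $M$, we have $K_1\le L$. Write $x=x(y)$.

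*Step 1: a character sum.* Let $\omega$ be a primitive complex cube root of unity. Orthogonality of characters gives
$$3^{KD+K_1}C=\sum_{\theta\in\mathbb F_3^{K_1}}\omega^{-\langle\theta,u_0\rangle}\,\Sigma_\theta,\qquad\Sigma_\theta=\sum_y\sum_{\alpha\in\mathbb F_3^{KD}}\omega^{\langle\theta,Gx\rangle+\langle\alpha,Ax-u\rangle}.\tag{4}$$
Put $\nu=KD+K_1+L\le9L$. Since $0\le C<3^L$, it suffices to compute (4) in $\mathbb Z[\omega]$ modulo $3^\nu$. We enumerate the $2^{O(L/\lambda)}$ values of $\theta$. Fix one of them.

Write $\alpha=(\alpha_g)_g$, where $\alpha_g\in\mathbb F_3^K$ corresponds to the rows at $g$. For $c\in I$, let $g(c)$ be the vertex at which $c$ lies. The bit $x_c$ depends only on $y_{g(c)}$. Consequently,
$$\omega^{\langle\theta,Gx\rangle-\langle\alpha,u\rangle}=\prod_g\varphi_g(y_g,\alpha_g)$$
for explicit functions $\varphi_g$ whose values are powers of $\omega$.

Let $\mathcal P$ be the set of pairs $(g,c)$ with $\operatorname{dist}(g,g(c))\le4R$. For such a pair, define
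$$\gamma_{g,c}=\omega^{\sum_{k\text{ at }g}\alpha_kA_{k,c}}-1.$$
This depends only on $\alpha_g$ and is divisible by $1-\omega$. Since $A$ has range $4R$ and each $x_c$ is zero or one,
$$\omega^{\langle\alpha,Ax\rangle}=\prod_{(g,c)\in\mathcal P}(1+\gamma_{g,c}x_c).$$

*Step 2: truncating the degree.* Put $\kappa=\lceil\log\lambda\rceil$ and $T=\lfloor Q/\kappa\rfloor$. Choose $T$ disjoint blocks of $\kappa$ coordinates of the cube. Say that $(g,c)$ *crosses* block $t$ if $g$ and $g(c)$ differ on that block. A pair in $\mathcal P$ crosses at most $4R$ blocks.

Introduce indeterminates $\xi_0,\dots,\xi_T$, and define
$$\xi_{g,c}=\xi_0\prod_{t\text{ crossed by }(g,c)}\xi_t,\qquad F(\xi)=\sum_{y,\alpha}\ \prod_g\varphi_g\prod_{(g,c)\in\mathcal P}(1+\gamma_{g,c}x_c\,\xi_{g,c}).$$
Then $\Sigma_\theta=F(1,\dots,1)$. For $d=(d_0,\dots,d_T)$, let $F_d$ be the coefficient of $\xi^d$.

The coefficient $F_d$ is divisible by $(1-\omega)^{d_0}$, and $(1-\omega)^2=-3\omega$. With $J=2\nu\le18L$, it follows that
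$$\Sigma_\theta\equiv\sum_{d:\,d_0<J}F_d\pmod{3^\nu}.$$
Moreover, $F_d=0$ unless $d_t\le d_0$ for all $t$ and $\sum_{t=1}^Td_t\le4Rd_0$. So at most $J^{T+1}$ coefficients are needed. For each of them, there is a block $t\ge1$ with
$$d_t\le q:=\lfloor4RJ/T\rfloor=O\!\left(\frac{L(\log\lambda)^{3/2}}{\sqrt\lambda}\right).$$
Fix such a vector $d$ and such a block $t$.

*Step 3: removing the crossings.* Fix $y$ and $\alpha$. In the product that defines $F$, replace $x_c$ by a new indeterminate $z_c$ in every factor that crosses block $t$. Leave the other factors unchanged. Let $\Psi_{y,\alpha}(z)$ be the coefficient of $\xi^d$ in this product. Each occurrence of a variable $z_c$ comes with one factor $\xi_t$, so $\Psi_{y,\alpha}$ has degree at most $q$.

On Boolean inputs, $\Psi_{y,\alpha}$ agrees with a multilinear polynomial of degree at most $q$. Möbius inversion gives
$$\Psi_{y,\alpha}(x)=\sum_{\substack{U'\subseteq U\subseteq I\\|U|\le q}}(-1)^{|U\setminus U'|}\Big(\prod_{c\in U}x_c\Big)\Psi_{y,\alpha}(\mathbf 1_{U'}),$$
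where $\mathbf 1_{U'}$ is the indicator vector of $U'$. Hence $F_d=\sum_{y,\alpha}\Psi_{y,\alpha}(x)$ is a signed sum, over the pairs $(U',U)$, of the coefficient of $\xi^d$ in
$$\sum_{y,\alpha}\ \prod_{c\in U}x_c\ \prod_g\varphi_g\prod_{\substack{(g,c)\in\mathcal P\\\text{not crossing }t}}(1+\gamma_{g,c}x_c\,\xi_{g,c})\prod_{\substack{(g,c)\in\mathcal P\\\text{crossing }t}}\big(1+\gamma_{g,c}\mathbf 1[c\in U']\,\xi_{g,c}\big).\tag{5}$$

Partition the cube into $2^\kappa$ classes according to the coordinates in block $t$. Every factor in (5) depends on the variables $(y_g,\alpha_g)$ of a single class. For the first two products this is immediate. A non-crossing factor depends on $\alpha_g$ and $y_{g(c)}$, and these two vertices are in the same class. A crossing factor now depends only on $\alpha_g$.

Therefore (5) is a product of $2^\kappa$ sums, one for each class. Each sum has at most
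$$\big(2^{2L/D}3^K\big)^{D/2^\kappa}\le2^{14L/\lambda}$$
terms, and we evaluate it directly.

*Step 4: running time.* We compute with polynomials over $\mathbb Z[\omega]/(3^\nu)$, modulo $\xi_0^J,\dots,\xi_T^J$. One operation takes time
$$J^{O(T)}\operatorname{poly}(L)=2^{O(\lambda\log L)}=2^{O(L/\lambda)}.$$
Each term has $\operatorname{poly}(L)$ factors, and there are $2^{O(L/\lambda)}$ choices of $\theta$ and $d$.

It remains to count the pairs $(U',U)$. Let $n=\lceil72L\lambda\rceil\ge|I|$, and choose an integer $q_0=\Theta(L(\log\lambda)^{3/2}/\sqrt\lambda)$ with $q\le q_0\le n$. The number of pairs is at most
$$\sum_{j\le q_0}2^j\binom nj\le\left(\frac{2en}{q_0}\right)^{q_0}=2^{O(q_0\log\lambda)}=2^{O(L\eta(M))}.$$
This dominates the other factors. ∎

**Proof of Theorem 2.** Apply Lemma 3, and consider one of the resulting cube networks. Draw $H$ and $H_0$. Compute $X=S+B$ by Lemma 4. By Gaussian elimination, write $B=B_1B_2$, where $B_2$ has $\rho\le144L/\lambda$ rows.

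Since $\Delta=(\mathrm{Id}-S)-B_1B_2$, the conditions $H\Delta x=0$ and $H_0\Delta x=0$ hold if and only if there is a vector $v\in\mathbb F_3^\rho$ with
$$H(\mathrm{Id}-S)x=HB_1v,\qquad B_2x=v,\qquad H_0\Delta x=0.$$
Such a vector is unique, because $v=B_2x$.

The matrix $H(\mathrm{Id}-S)$ has range $4R$ and $K$ rows at each vertex. The other two systems have $\rho+K_0=O(L/\lambda)$ rows together. We apply Lemma 6 for each of the $2^{O(L/\lambda)}$ vectors $v$ and add the results. Every solution is counted. By Lemma 5, no other tuple is counted, except with probability at most $2^{-L/\lambda}$.

Summing over all cube networks takes time $2^{O(L\eta(M))}$. The total error probability is at most $2^{2L/\sqrt M}\cdot2^{-L/\lambda}\le2^{-L/(2\lambda)}$. ∎

### A.3 The main theorem and its corollaries

**Proof of Theorem 3.** If $16\le\mu<M_0^4$, then $\eta(\mu)$ is bounded below by a positive absolute constant, and exhaustive search meets the bound.

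Otherwise, apply Lemma 1. Apply Theorem 1 to each resulting network, and Theorem 2 to each resulting short network. Combine the counts with the given integer coefficients. The error probability is at most
$$2^{O(b)}\left(2^{-L}+2^{M^2}2^{-L/(2\lambda)}\right).$$
Since $M^2\le b=L/M$, this is less than $1/3$ when $M_0$ is large enough.

The running time is $2^{O(L\eta(M))}\operatorname{poly}(\|\mathcal I\|)$. Finally, $L\le3W$ and $M=\lfloor\mu^{1/4}\rfloor$, so $L\eta(M)=O(W\eta(\mu))$. ∎

**Proof of Corollary 1.** Use unit weights and $N_i=N$. Then $\mu=m$ and $W\le2m\log N$, so Theorem 3 gives the count.

To find a tuple, fix the rows of the tables one at a time, each time keeping the count positive. This takes at most $mN$ further calls. We reduce the error of each call to $O(1/(mN))$ by repetition.

For a conjunctive query, create one table per atom, after removing the tuples that conflict with constants or repeated variables in that atom. The query is true if and only if the join of these tables is nonempty. ∎

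**Proof of Corollary 2.** Introduce a variable for every edge and a private variable for every vertex. The table of vertex $i$ has one row for each label $y_i$. This row records $y_i$ and the values $f_{e,i}(y_i)$ for all incident edges $e$. The tuples of the join correspond bijectively to the satisfying labelings. ∎

**Proof of Corollary 3.** Each empirical conditional has at most $N$ nonzero entries. Each entry is at most one and has denominator at most $N$. Multiply every table by $N!$, and delete the rows that conflict with the fixed variables. The resulting weights are integers with at most $N^2$ bits. Apply Theorem 3 with $N_i=N^2$ for all $i$, and divide the result by $(N!)^m$. ∎
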